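# Periodic Rosen continued fractions and the regular heptagon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke group $G_7$ has infinitely many orbits on the projective line over its trace field $\mathbb Q(\cos(\pi/7))$. This answers a question of Winsor in the first open case, where the number of orbits had once been conjectured to be two. In fact every congruence class, to any modulus, contains infinitely many inequivalent numbers with an eventually periodic Rosen expansion. As a consequence, the double heptagon has infinitely many inequivalent pseudo-Anosov directions with vanishing Sah–Arnoux–Fathi invariant.

*2020 Math. Subj. Class.*: 11J70, 20H10, 37E05.

## 1. Introduction

In 1954 David Rosen [14] attached a continued fraction to each of the Hecke groups
$$G_q=\langle S,T\rangle,\qquad S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad T=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\quad \lambda=2\cos(\pi/q).$$
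Thirteen years later, Leutbecher [8] settled its arithmetic in the case of the pentagon.

**Theorem 1.1.** *For $q=5$, a real number has a finite Rosen expansion if and only if it belongs to $\mathbb Q(\lambda)$. Equivalently, $G_5$ is transitive on $\mathrm P^1\mathbb Q(\lambda)$.*

Rosen's expansion is generated by the Gauss-type map
$$F(x)=|x|^{-1}-\lambda\bigl\lfloor|\lambda x|^{-1}+1/2\bigr\rfloor$$
on $[-\lambda/2,\lambda/2)$. It is finite precisely at the cusps of $G_q$, and eventually periodic precisely at the fixed points of hyperbolic elements [14], [16]. For Gauss-type maps over the modular group, the eventually periodic points are the quadratic irrationals, and Panti [12] has described the purely periodic ones for a wide class of such maps. As he points out, for Hecke groups we do not even know which points are eventually periodic.

The difficulty is already present inside the field $\mathbb Q(\lambda)$. Analogues of Theorem 1.1 hold as long as the invariant trace field is at most quadratic [9]. The first cubic case is $q=7$, and there reduction modulo $2$ shows that there are at least two orbits [2]. Indeed, the unit $\lambda^2-1$ has a periodic expansion [15], [1]. Hanson, Merberg, Towse and Yudovina [6] conjectured that there are exactly two orbits, told apart by their reductions modulo $2$. Boulanger [3] found a third one. A computer search by Winsor [19] raised the count to $24$, and showed that the integer $671$ is not a cusp, although it is congruent to one modulo $2$.

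In the same paper Winsor proved that $G_{18}$ has infinitely many orbits on $\lambda\mathbb Q(\lambda^2)\cup\{\infty\}$. He asked whether this holds whenever the invariant trace field has degree at least three [19, Question 1.3], and reported that he could not extend his construction to $q=7$. We settle that case.

From now on $q=7$, and we write $G=G_7$, $K=\mathbb Q(\lambda)$, and $O=\mathbb Z[\lambda]$. The ring $O$ is the ring of integers of $K$, and is a principal ideal domain. A *congruence class* is a fiber of the reduction $\mathrm P^1K\to\mathrm P^1(O/NO)$, for some integer $N\ge1$. A *special point* is an element $x\in K$ fixed by a hyperbolic element of $G$. Its *length* $\ell(x)$ is the translation length of a generator of its stabilizer in $G/\{\pm1\}$, and depends only on the orbit of $x$. Our main result is the following.

**Theorem 1.2.** *Every congruence class contains special points from infinitely many $G$-orbits. More precisely, there is an absolute constant $L_0$ such that, for $L\ge L_0$, every congruence class meets at least*
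$$L^{\frac12\log\log L}$$
*orbits of special points of length at most $L$.*

**Corollary 1.3.**

1. *The Rosen map for $q=7$ has infinitely many periodic cycles contained in $K$.*
2. *No congruence class is contained in a finite union of $G$-orbits. In particular, no congruence condition forces an element of $K$ to be a cusp.*
3. *The double regular heptagon has infinitely many directions, pairwise inequivalent under its Veech group, that have vanishing Sah–Arnoux–Fathi invariant and are fixed by affine pseudo-Anosov maps.*

Winsor's families for $q=18$ are obtained by repeating fixed blocks of partial quotients, as in the constructions of Wilson [18] and McMullen [10] for real quadratic fields. Our proof has two different ingredients.

- (a) A polynomial identity turns a product $T^MQ^M$, with $Q$ parabolic, into another product of the same form whose eigenvalues are the seventh powers of the old ones. It requires $7\mid M$ and replaces $M$ with $7M$, so it can be iterated.
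- (b) The group $G$ contains such a product with eigenvalues in $K$ and $M=602=7\cdot86$.

Neither ingredient decides whether every element of $K$ is a cusp or a special point, as conjectured in [6], [3], and we leave that problem open. Theorem 1.2 shows that it cannot be solved by exhibiting a finite list of periods.

In §2 we introduce the data, called seeds, that encode the products above, and we state (a) as Theorem 2.4. In §3 we give two examples, the second of which is (b). We prove Theorem 2.4 in §4, and count the resulting orbits in §5. In §6 we distribute these orbits among congruence classes, obtaining Theorem 1.2 and Corollary 1.3.

## 2. Special points and seeds

Let $u=\lambda^2-1$. The elements $1,\lambda,u$ form a $\mathbb Z$-basis of $O$, and
$$\lambda^2=1+u,\qquad \lambda u=\lambda+u,\qquad u^2=1+\lambda+u.$$
Both $\lambda$ and $u$ are units, $u-u^{-1}=\lambda$, and $O=\mathbb Z[\lambda^2]$. Writing $\langle x,y,z\rangle$ for $x+y\lambda+zu$, we have
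$$\lambda\langle x,y,z\rangle=\langle y,\ x+z,\ y+z\rangle,\qquad u\langle x,y,z\rangle=\langle z,\ y+z,\ x+y+z\rangle.\tag{2.1}$$

If $x$ is special, we denote by $x^*$ the other fixed point of its stabilizer; thus $(gx)^*=gx^*$ for $g\in G$. We will tell orbits apart by means of the following standard fact about closed geodesics.

**Lemma 2.1.** *Let $x$ be a special point. Modulo $\lambda\mathbb Z$, its orbit contains at most $\ell(x)$ points $y$ such that $|y-y^*|\ge4$.*

*Proof.* Let $B=\{\operatorname{Im}z>1\}$. The part of $B$ with $|\operatorname{Re}z|<\lambda/2$ lies in the standard fundamental domain of $G$. Hence $gB\cap B\ne\emptyset$ implies $g\in\pm\langle T\rangle$.

Let $\gamma$ be the geodesic joining $x^*$ to $x$. If $y=gx$ satisfies $|y-y^*|\ge4$, then $g\gamma$ is a semicircle of radius at least $2$. Therefore $\gamma\cap g^{-1}B$ is an arc of length at least $2\operatorname{arccosh}2>1$. Choose one such $g$ for each class of points $y$ modulo $\lambda\mathbb Z$, and project the arcs to the circle $\gamma/\operatorname{Stab}(x)$, which has length $\ell(x)$.

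Suppose that $z\in\gamma\cap g^{-1}B$ and $hz\in\gamma\cap g_1^{-1}B$, where $g,g_1$ are among the chosen elements and $h\in\operatorname{Stab}(x)$. Then $g_1hg^{-1}\in\pm\langle T\rangle$, so that $g_1x-gx\in\lambda\mathbb Z$ and $g_1=g$. It follows that $h$ is not hyperbolic, whence $h=\pm1$. The arcs thus project injectively and have disjoint images. ∎

Let $e=(1,0)^{\mathrm T}$. For $w=ge$ in the orbit $Ge\subset O^2$, we set $Q_w=gT^{-1}g^{-1}\in G$. This matrix depends only on $w$, since
$$Q_wv=v+\lambda\det(v,w)\,w\tag{2.2}$$
for every vector $v$.

**Definition 2.2.** A *seed* is a triple $(w,M,s)$, where $w=(b,c)^{\mathrm T}\in Ge$, $M$ is a positive integer, and $s>1$ is an element of $K$, such that
$$M\lambda c=s-s^{-1}.$$
We call $M$ the *level* of the seed, and we write $\delta=s-s^{-1}$.

For a seed we have $c>0$, so $(e,w)$ is a basis of $K^2$. In this basis
$$T=\begin{pmatrix}1&\delta/M\\0&1\end{pmatrix},\qquad Q_w=\begin{pmatrix}1&0\\\delta/M&1\end{pmatrix}.\tag{2.3}$$

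**Lemma 2.3.** *Let $(w,M,s)$ be a seed and $r$ a positive divisor of $M$. Then $x=(b+rs)/c$ is a special point, and*
$$\ell(x)\le4\log s,\qquad |x-x^*|>M\lambda.$$

*Proof.* In the basis $(e,w)$, the element $T^{rM}Q_w^{M/r}$ of $G$ has matrix
$$\begin{pmatrix}1+\delta^2&r\delta\\\delta/r&1\end{pmatrix}.$$
If $\sigma^2=1+\delta\sigma$, then $(r\sigma,1)^{\mathrm T}$ is an eigenvector with eigenvalue $\sigma^2$. The two roots are $\sigma=s$ and $\sigma=-s^{-1}$. Our element is therefore hyperbolic, of translation length $4\log s$, and its fixed points are $x$ and $x^*=(b-rs^{-1})/c$. Finally, $x-x^*=r(s+s^{-1})/c>\delta/c=M\lambda$. ∎

By Lemmas 2.1 and 2.3, seeds of unbounded level give infinitely many orbits. The next theorem produces them out of a single seed.

**Theorem 2.4.** *Let $(w,M,s)$ be a seed of level $M=7m$, with $m$ an integer. Let $t$ be a positive divisor of $M$, write $Q=Q_w$, and set*
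$$w'=Q^{7m/t}\,T^{7mt}\,Q^{-7m/t}\,T^{-mt}\,Q^{49m/t}\,T^{mt}\,w.$$
*Then $(w',7M,s^7)$ is a seed. Moreover $w'=t\alpha e+\beta w$, where*
$$7\alpha=\delta^5+6\delta^3+7\delta,\qquad 7\beta=\delta^6+7\delta^4+14\delta^2+7.\tag{2.4}$$

Before proving Theorem 2.4, we show that its hypothesis can be met.

## 3. Two examples

**Example 3.1.** Since $u-u^{-1}=\lambda$, the triple $\bigl((0,1)^{\mathrm T},1,u\bigr)$ is a seed, and Lemma 2.3 returns the classical special point $u$. Several of the periods found by Winsor [19] come from seeds as well, of level $13$ with $s=u^6$, or of level $58$ with $s=u^{14}$. None of these levels is divisible by $7$.

**Example 3.2.** Let
$$(a_1,\ldots,a_{12})=(3,-1,-1,1,-1,1,2,1,-1,2,-1,-1),$$
and define $k_{-1}=0$, $k_0=1$, $k_j=a_j\lambda k_{j-1}-k_{j-2}$. The matrix
$$S^{-1}T^{-a_j}=\begin{pmatrix}0&1\\-1&a_j\lambda\end{pmatrix}$$
sends $(k_{j-2},k_{j-1})^{\mathrm T}$ to $(k_{j-1},k_j)^{\mathrm T}$, and $(k_{-1},k_0)^{\mathrm T}=Se$. Hence
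$$w_0=(b_0,c_0)^{\mathrm T}=(k_{11},k_{12})^{\mathrm T}$$
belongs to $Ge$. The rule (2.1) gives the following values.

| $j$ | $a_j$ | $k_j$ |
|---:|---:|:---|
| 1 | $3$ | $\langle0,3,0\rangle$ |
| 2 | $-1$ | $\langle-4,0,-3\rangle$ |
| 3 | $-1$ | $\langle0,4,3\rangle$ |
| 4 | $1$ | $\langle8,3,10\rangle$ |
| 5 | $-1$ | $\langle-3,-22,-16\rangle$ |
| 6 | $1$ | $\langle-30,-22,-48\rangle$ |
| 7 | $2$ | $\langle-41,-134,-124\rangle$ |
| 8 | $1$ | $\langle-104,-143,-210\rangle$ |
| 9 | $-1$ | $\langle184,448,477\rangle$ |
| 10 | $2$ | $\langle1000,1465,2060\rangle$ |
| 11 | $-1$ | $\langle-1649,-3508,-4002\rangle$ |
| 12 | $-1$ | $\langle2508,4186,5450\rangle$ |

In particular, $\lambda c_0=\langle4186,7958,9636\rangle$.

On the other hand, $u^7=\langle31,56,70\rangle$ and $u^{-7}=\langle19,-28,14\rangle$, so that
$$u^7-u^{-7}=4f,\qquad f=\langle3,21,14\rangle.\tag{3.1}$$
We have $f^2=\langle646,910,1309\rangle$ and $f^3=\langle39374,74851,90636\rangle$. Therefore
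$$u^{21}-u^{-21}=64f^3+12f=\langle2519972,\ 4790716,\ 5800872\rangle=602\,\lambda c_0.$$
This proves that
$$(w_0,\ 602,\ u^{21})\ \text{ is a seed.}\tag{3.2}$$

**Remark 3.3.** The verification above does not depend on how the word was found, but the method may be of use for other groups. The unit $u^{42}$ is congruent to $1$ modulo the comparatively large integer $602$. As a result, the required denominator $c_0$ has the small norm $2^3\cdot7\cdot13\cdot29\cdot127$. One can then list short initial and final segments of a possible word, and match them modulo the primes dividing $c_0$.

## 4. Proof of Theorem 2.4

All six exponents are integers, so $w'\in Ge$. We give the vector $tXe+Yw$ the coordinates $(X,Y)$. By (2.3), the matrix $T^{kt}$ adds $k\delta Y/M$ to $X$, and the matrix $Q^{k/t}$ adds $k\delta X/M$ to $Y$. We start from $w=(0,1)$ and apply the six factors from right to left, recording the coordinate that changes:
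$$\begin{aligned}
T^{mt}&:\quad X=\tfrac17\delta,\\
Q^{49m/t}&:\quad Y=1+\delta^2,\\
T^{-mt}&:\quad X=-\tfrac17\delta^3,\\
Q^{-7m/t}&:\quad Y=1+\delta^2+\tfrac17\delta^4,\\
T^{7mt}&:\quad X=\delta+\tfrac67\delta^3+\tfrac17\delta^5,\\
Q^{7m/t}&:\quad Y=1+2\delta^2+\delta^4+\tfrac17\delta^6.
\end{aligned}$$
This proves (2.4). The second entry of $w'$ is $c'=\beta c$, and hence
$$7M\lambda c'=7\beta\delta=\delta^7+7\delta(\delta^2+1)^2=s^7-s^{-7}.$$
The last equality is the classical identity
$$(x+y)^7-x^7-y^7=7xy(x+y)(x^2+xy+y^2)^2,$$
evaluated at $x=s$, $y=-s^{-1}$. ∎

**Remark 4.1.** The computation is formal and works in every Hecke group. There are shorter versions for the primes $3$ and $5$. If $3\mid M$, then $Q^MT^{M/3}w$ gives a seed with parameters $(3M,s^3)$. If $5\mid M$, then $Q^{-M}T^{-M/5}Q^{5M}T^{M/5}w$ gives one with parameters $(5M,s^5)$. In terms of partial quotients, each power of $Q$ is a folded word, in the sense of [13].

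## 5. Counting orbits

The prime $2$ is inert in $K$, so $O/2O=\mathbb F_8$. We say that a point of $\mathrm P^1K$ has *type II* if it reduces modulo $2$ to $u$ or $u^{-1}$, and *type I* otherwise.

On $\mathrm P^1\mathbb F_8$ the matrix $S$ acts by inversion and $T$ by adding $\lambda=u+u^{-1}$, so both exchange $u$ and $u^{-1}$. The element $TS$ has projective order $7$ and moves $0$, so it permutes the other seven points cyclically. The two types thus correspond to the two orbits of $G$ on $\mathrm P^1\mathbb F_8$, and cusps have type I. This is the obstruction of [2], and the conjecture of [6] was that each type is a single orbit.

**Theorem 5.1.** *Let $L_n=84\cdot7^n\log u$. For every $n\ge0$ and each of the two types, there are at least $(n+1)!/L_n$ orbits of special points of that type and of length at most $L_n$.*

*Proof.* We start from the seed (3.2) and apply Theorem 2.4 repeatedly. At step $i=0,\ldots,n-1$ we choose any
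$$t_i\in\{1,7,\ldots,7^{i+1}\}.$$
This yields seeds $(w_i,M_i,s_i)$ with
$$M_i=602\cdot7^i,\qquad s_i=u^{21\cdot7^i},$$
and $t_i$ does divide $M_i$. There are $(n+1)!$ sequences of choices. Write $w_i=(b_i,c_i)^{\mathrm T}$, and let $\delta_i,\alpha_i,\beta_i$ be the quantities attached to the $i$-th seed. Among these, only $b_i$ depends on the choices.

For $r=1$ and $r=2$, Lemma 2.3 gives the special point
$$x=\frac{b_n}{c_n}+\frac{rs_n}{c_n},\tag{5.1}$$
which satisfies $\ell(x)\le4\log s_n=L_n$ and $|x-x^*|>4$.

*Claim 1.* The point (5.1) has type I if $r=2$, and type II if $r=1$.

*Proof of Claim 1.* The point is represented by the vector $rs_ne+w_n$. For $r=2$ this vector is congruent modulo $2$ to $w_n\in Ge$, and the type is I.

Let $r=1$. By (3.1) we have $u^{14}\equiv1\pmod4$. Each $s_i$ is an odd power of $u^7$, so $s_i\equiv u^7$ and $\delta_i\equiv0\pmod 4$. By (2.4) we get $7w_{i+1}\equiv7w_i$, and thus $w_n\equiv w_0\pmod4$. Example 3.2 gives
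$$u^7\equiv b_0\equiv\langle3,0,2\rangle,\qquad c_0\equiv\langle0,2,2\rangle\pmod4.$$
Therefore $s_ne+w_n\equiv2(1,\lambda+u)^{\mathrm T}\pmod4$. Dividing by $2$, we see that $x$ reduces to $(\lambda+u)^{-1}$. This equals $u$ in $\mathbb F_8$, because $u(\lambda+u)=\langle1,2,2\rangle$.

*Claim 2.* For fixed $r$, the $(n+1)!$ points (5.1) are pairwise distinct modulo $\lambda\mathbb Z$.

*Proof of Claim 2.* The second summand in (5.1) does not depend on the choices. By Theorem 2.4, the first one is
$$\frac{b_n}{c_n}=\frac{b_0}{c_0}+\sum_{i<n}t_i\eta_i,\qquad \eta_i=\frac{\alpha_i}{\beta_ic_i}=\frac{\lambda M_i}{\delta_i^2}\cdot\frac{\delta_i\alpha_i}{\beta_i}.$$
We have $\delta_0>10^7$ and $\delta_{i+1}>\delta_i^7$, so that $\delta_i>M_i$ for every $i$. By (2.4), the ratio $\delta_i\alpha_i/\beta_i$ lies strictly between $1/2$ and $1$. Setting $\theta_i=\lambda M_i^2/\delta_i^2$, we obtain $0<t_i\eta_i<\theta_i$ and
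$$\theta_{i+1}<\frac{49\lambda M_i^2}{\delta_i^{14}}<\frac{\lambda M_i}{4\delta_i^2}<\frac{\eta_i}2<\frac{\theta_i}2.$$
It follows that $\sum_{j>i}\theta_j<\eta_i$.

If two sequences of choices first differ at $i$, their $i$-th terms differ by at least $\eta_i$, and the later terms cannot compensate. Thus the sums $\sum t_i\eta_i$ are pairwise distinct. They all lie in $[0,2\theta_0)$, and $2\theta_0<\lambda$, so the claim holds.

By Lemma 2.1, a single orbit contains at most $L_n$ of the points in Claim 2. The theorem follows. ∎

## 6. Congruence classes

It remains to show that the type is the only congruence invariant of an orbit. Results of this kind are familiar; see [7] for prime moduli, and [11] for the adelic point of view. We include a proof of the statement we need.

**Lemma 6.1.** *Let $x,y\in\mathrm P^1K$ have the same type. Then for every $N\ge1$ there exists $g\in G$ such that $gx\equiv y\pmod N$.*

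*Proof.* Since $S^2=-1$ and $(TS)^7=\pm1$, the group $G$ is generated by $-1$ and the conjugates of $T$. Up to sign, every element is therefore a product of powers $Q_w^k=1+k(Q_w-1)$. If $p^a$ exactly divides $N$, we can replace each exponent $k$ by one that is congruent to $k$ modulo $p^a$ and to $0$ modulo $N/p^a$. The product is then unchanged modulo $p^a$, and trivial modulo $N/p^a$. Thus we may assume $N=p^a$.

*Step 1: the case $a=1$.* For $p=2$ this was shown at the beginning of §5. For odd $p$ we prove that $G$ is transitive on $\mathrm P^1(O/pO)$.

We use Dickson's theorem [5, Chapter 2, Theorem 8.4]: if $\mu\ne0$ generates a finite field $\mathbb F$ of odd order different from $9$, then $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\mu&1\end{smallmatrix}\right)$ generate $\mathrm{SL}_2\mathbb F$. A diagonal conjugation brings $T$ and $ST^{-1}S^{-1}$ to this form, with $\mu=\lambda^2$. The residue fields of $O=\mathbb Z[\lambda^2]$ have order $p$ or $p^3$. Hence $G$ maps onto $\mathrm{SL}_2(O/\mathfrak p)$ for every prime $\mathfrak p$ above $p$, and we are done if $p$ is inert.

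If $p$ splits, then $p\ge13$, and we have three surjections of $G$ onto the simple group $\mathrm{PSL}_2\mathbb F_p$. The automorphisms of that group are conjugations by $\mathrm{PGL}_2\mathbb F_p$, and so preserve the square of the trace. The element $\operatorname{tr}(TS)^2=\lambda^2$ generates the ring $O/pO=\mathbb F_p^3$, so its three residues are distinct. Therefore the three surjections have distinct kernels. By Goursat's lemma, $G$ maps onto the product of the three simple groups.

There remains $p=7$, for which $7O=\mathfrak p^3$. The element $3\lambda-1$ has norm $-7$ and generates $\mathfrak p$. The matrix $A=T^3S$ has trace $3\lambda$ and lower left entry $1$, and
$$-A^3=3\lambda-(9\lambda^2-1)A.$$
Thus $-A^3$ is congruent to the identity modulo $\mathfrak p$, but not modulo $\mathfrak p^2$. The kernel of $\mathrm{SL}_2(O/\mathfrak p^2)\to\mathrm{SL}_2\mathbb F_7$ is the irreducible module $\mathfrak{sl}_2\mathbb F_7$, so $G$ maps onto $\mathrm{SL}_2(O/\mathfrak p^2)$. Since $\mathfrak{sl}_2\mathbb F_7$ is a perfect Lie algebra, commutators fill the next kernel. Hence $G$ maps onto $\mathrm{SL}_2(O/7O)$.

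*Step 2: lifting.* Let $W\subseteq\mathfrak{sl}_2(O/pO)$ be the $\mathbb F_p$-span of the matrices $Q_w-1$. We claim that, for every unimodular vector $v$,
$$\{\det(v,Zv):Z\in W\}=O/pO.\tag{6.1}$$

Let $p$ be odd. The space $W$ is stable under conjugation by $G$, and
$$Q_wZQ_w^{-1}-Q_w^{-1}ZQ_w=2[Q_w-1,Z].$$
So $W$ is a Lie algebra. It contains $\left(\begin{smallmatrix}0&\lambda\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\\lambda&0\end{smallmatrix}\right)$, which generate $\mathfrak{sl}_2(O/pO)$ because $\lambda$ is a unit and $O=\mathbb Z[\lambda^2]$. This gives (6.1).

Let $p=2$. The $\mathbb Z$-span of $Ge$ is stable under $S$ and $T-1$, and hence equals $O^2$. So the elements $\det(v,w)$ span $\mathbb F_8$ over $\mathbb F_2$, and their squares do too. By (2.2) we have $\det(v,(Q_w-1)v)=\lambda\det(v,w)^2$, and (6.1) follows again.

Suppose now that two points agree modulo $p^j$, with $j\ge1$. Modulo $p^{j+1}$, we represent them by unimodular vectors $v,v'$ with $v'\equiv v\pmod{p^j}$, and we write $\det(v',v)=p^jd$. By (6.1) there is $Z=\sum k_w(Q_w-1)$ such that $\det(v,Zv)\equiv-d\pmod p$. The element $g=\prod Q_w^{k_wp^j}$ is congruent to $1+p^jZ$ modulo $p^{j+1}$, so that
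$$\det(v',gv)\equiv p^j\bigl(d+\det(v,Zv)\bigr)\equiv0\pmod{p^{j+1}}.$$
We conclude by induction on $j$. ∎

*Proof of Theorem 1.2.* Let $y$ belong to the given congruence class. By Lemma 6.1, the class meets every orbit having the type of $y$. Given $L$ large, choose $n$ with $L_n\le L<L_{n+1}$, where $L_n$ is as in Theorem 5.1. Then $n=\log L/\log7+O(1)$. By that theorem, the class meets at least $(n+1)!/L_n$ orbits of special points of length at most $L$. Stirling's formula gives
$$\log\frac{(n+1)!}{L_n}=\Bigl(\frac1{\log7}+o(1)\Bigr)\log L\,\log\log L.$$
Since $\log7<2$, the stated bound holds for all $L$ beyond an absolute constant. ∎

*Proof of Corollary 1.3.* Every orbit of special points meets $[-\lambda/2,\lambda/2)$, and $F$ carries each such point into a periodic cycle contained in $K$ [16]. The branches of $F$ belong to the extension of $G$ by $x\mapsto-x$, which has index two. Each cycle thus accounts for at most two $G$-orbits, and (1) follows. Statement (2) is immediate.

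For (3), the Veech group of the double heptagon is conjugate to $G$ [17]. After the corresponding linear change of coordinates, the directions with vanishing Sah–Arnoux–Fathi invariant are exactly the points of $\mathrm P^1K$ [4], [1]. Hyperbolic elements of the Veech group are the derivatives of affine pseudo-Anosov maps, so the special points of Theorem 1.2 are the required directions. ∎

## References

[1] P. Arnoux and T. A. Schmidt. Veech surfaces with nonperiodic directions in the trace field. *J. Mod. Dyn.* 3 (2009), 611–629.

[2] W. Borho and G. Rosenberger. Eine Bemerkung zur Hecke-Gruppe $G(\lambda)$. *Abh. Math. Sem. Univ. Hamburg* 39 (1973).

[3] J. Boulanger. Central points of the double heptagon translation surface are not connection points. arXiv:2009.01748.

[4] K. Calta and J. Smillie. Algebraically periodic translation surfaces. *J. Mod. Dyn.* 2 (2008).

[5] D. Gorenstein. *Finite Groups.* Harper & Row, 1968.

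[6] E. Hanson, A. Merberg, C. Towse, and E. Yudovina. Generalized continued fractions and orbits under the action of Hecke triangle groups. *Acta Arith.* 134 (2008), 337–348.

[7] M.-L. Lang, C.-H. Lim, and S.-P. Tan. Principal congruence subgroups of the Hecke groups. *J. Number Theory* 85 (2000).

[8] A. Leutbecher. Über die Heckeschen Gruppen $\mathfrak G(\lambda)$. *Abh. Math. Sem. Univ. Hamburg* 31 (1967).

[9] C. T. McMullen. Teichmüller geodesics of infinite complexity. *Acta Math.* 191 (2003), 191–223.

[10] C. T. McMullen. Uniformly Diophantine numbers in a fixed real quadratic field. *Compos. Math.* 145 (2009).

[11] C. T. McMullen. Billiards in regular polygons. *Enseign. Math.* 72 (2026), 409–446.

[12] G. Panti. Purely periodic continued fractions and graph-directed iterated function systems. *Ramanujan J.* (2024). arXiv:2307.16658.

[13] A. J. van der Poorten and J. Shallit. Folded continued fractions. *J. Number Theory* 40 (1992).

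[14] D. Rosen. A class of continued fractions associated with certain properly discontinuous groups. *Duke Math. J.* 21 (1954).

[15] D. Rosen and C. Towse. Continued fraction representations of units associated with certain Hecke groups. *Arch. Math.* 77 (2001).

[16] T. A. Schmidt and M. Sheingorn. Length spectra of the Hecke triangle groups. *Math. Z.* 220 (1995).

[17] W. A. Veech. Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards. *Invent. Math.* 97 (1989), 553–583.

[18] S. M. J. Wilson. Limit points in the Lagrange spectrum of a quadratic field. *Bull. Soc. Math. France* 108 (1980).

[19] K. Winsor. Hecke triangle groups and special hyperbolic elements. arXiv:2605.30064.
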